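\documentclass[10pt]{article}
\usepackage{mathptmx,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{conjecture}{Measure Conjecture for $\mathrm{Mod}(S)$}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\def\EL{\mathcal{EL}}
\def\PML{\mathbb P\mathcal{ML}}
\def\Mod{\mathrm{Mod}}
\def\C{\mathcal C}
\def\Cbar{\overline{\mathcal C}}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\Z{\mathcal Z}
\def\Mv{\mathfrak M}
\def\diam{\mathrm{diam}}
\def\d{\mathrm{d}}
\def\e{\varepsilon}

\begin{document}

\title{\textbf{Limit sets of positive measure\\ in the mapping class group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every closed surface of genus at least three, we construct finitely generated subgroups of the mapping class group whose limit sets are nowhere dense and have positive measure. This disproves the analogue of the Ahlfors Measure Conjecture proposed by Kent and Leininger.
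\end{abstract}

\section{Introduction}

Subgroups of the mapping class group $\Mod(S)$ are often studied by comparing them with Kleinian groups. McCarthy and Papadopoulos \cite{McP} attached to a subgroup $G$ a limit set $\Lambda_G$ and a domain of discontinuity $\Delta_G$ in Thurston's sphere $\PML(S)$, and Farb and Mosher \cite{FMo} defined convex cocompactness. Kent and Leininger showed that many Kleinian characterizations of convex cocompactness remain valid \cite{KLshadows}, but that uniform convergence on the limit set does not \cite{KLuniform}.

On the Kleinian side there are also theorems about \emph{all} finitely generated groups. The best known is the former Ahlfors Measure Conjecture \cite{Agol,CG,Canary}.

\begin{theorem}[Agol, Calegari--Gabai, Canary]
The limit set of a finitely generated Kleinian group either has measure zero or is the whole Riemann sphere.
\end{theorem}

The sphere $\PML(S)$ carries a natural Lebesgue measure class, and Kent and Leininger made the corresponding conjecture \cite[Section 2.1]{KLsurvey}.

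\begin{conjecture}
The limit set of a finitely generated subgroup of $\Mod(S)$ is a null set or a set of full measure in $\PML(S)$.
\end{conjecture}

Masur and Kerckhoff had proved that the limit set of the handlebody group is null \cite{Masur86,Kerckhoff,Gadre}. Kent and Leininger proved the same for every group acting cocompactly on a nonempty $\Delta_G$, and so for every convex cocompact group \cite{KLsurvey}. We show that the conjecture is false. Fix a probability measure $\nu$ in the Lebesgue class.

\begin{theorem}\label{main}
Let $S$ be a closed orientable surface of genus at least three, and let $\eta>0$. There is a finitely generated subgroup $G<\Mod(S)$, containing independent pseudo-Anosov elements, such that $\Lambda_G$ is nowhere dense, $\Delta_G\neq\emptyset$, and
\[ 1-\eta<\nu(\Lambda_G)<1 . \]
\end{theorem}

The group is built from an infinite path of subsurfaces, which we now describe. Fix a nonseparating curve $\alpha$ and a finite filling set of curves $\mu$ containing $\alpha$. A \emph{handle} is an isotopy class of essential one--holed tori in $S$. Two distinct handles are either disjoint or \emph{overlap}, meaning that their boundaries cross.

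A \emph{handle diagram} is a finite directed graph $\Theta$ with a handle $Z_v$ for each vertex $v$ and a label $\sigma_e\in\Mod(S)$ for each edge $e$, such that $Z_v$ and $\sigma_eZ_{v'}$ are disjoint when $e$ runs from $v$ to $v'$. The reverse $\bar e$ of $e$ has label $\sigma_e^{-1}$, and $\sigma(c)$ is the product of the labels along an edge path $c$.

A \emph{ray} is an infinite directed path $\omega=e_0e_1e_2\cdots$ in $\Theta$. A reduced edge path \emph{follows} $\omega$ if its length is at most six, or if deleting three edges from each end leaves a subpath of $\omega$ or of its reverse. We call $\omega$ \emph{admissible} if $n\mapsto e_n$ is computable and there is a constant $B$ such that, for every path $c$ from $v$ to $v'$ that follows $\omega$,
\begin{enumerate}
\item[(A1)] $Z_v$ and $\sigma(c)Z_{v'}$ overlap if $c$ has length at least two, and
\item[(A2)] $\d_{Z_v}(\mu,\sigma(c)\mu)\leq B$.
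\end{enumerate}
Here $\d_Z$ is the subsurface distance. Let $\Lambda(\omega)$ be the set of accumulation points of the curves $\sigma(e_0\cdots e_n)\alpha$ in the boundary $\EL(S)$ of the curve complex. Theorem \ref{main} comes from the next two results.

\begin{theorem}\label{embed}
Let $\omega$ be an admissible ray with $\Lambda(\omega)$ infinite. There is a finitely generated $G<\Mod(S)$, containing independent pseudo-Anosov elements, such that $\Lambda_G\neq\PML(S)$ and $\Lambda_G$ contains every uniquely ergodic lamination whose support lies in $\Lambda(\omega)$.
\end{theorem}

\begin{theorem}\label{ray}
For every $\eta>0$ there are an admissible ray $\omega$ in some handle diagram and an $h\in\Mod(S)$ such that the laminations with support in $h\Lambda(\omega)$ form a set of measure greater than $1-\eta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{embed} to the ray from Theorem \ref{ray}, and conjugate the resulting group by $h$. Almost every lamination is uniquely ergodic \cite{Masur82,Veech}, so $\nu(\Lambda_G)>1-\eta$. The complement of $\Lambda_G$ is open and nonempty, so it has positive measure, and its uniquely ergodic points lie in $\Delta_G$. A limit set other than $\PML(S)$ has empty interior \cite{McP}.
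\end{proof}

\subsection{Outline of the paper}

Theorem \ref{embed} is proved in Section \ref{groupsect}. Roughly, $G$ contains, for each $n$, the product of the first $n$ labels of $\omega$ followed by a mapping class that is supported in the current handle and encodes $n$. Passing from $n$ to $n+1$ involves two disjoint handles, and so takes place in a direct product of free groups. Higman's embedding theorem and Mihailova's fiber product supply finitely many elements that carry out all of these passages. These generators produce many other elements as well. Admissibility forces each of them to have a large projection to one of finitely many handles, and this keeps the limit set out of an open set.

Sections \ref{handlesect} and \ref{raysect} prove Theorem \ref{ray}. The difficulty is that almost every lamination has unbounded projections to handles, whereas (A2) demands bounded projections to the handles that the ray uses. We begin with a path in $\Mod(S)$ that accumulates on a set of large measure and push it off itself by rapidly growing Dehn twists. This gives (A2), and gives (A1) at long range. A general position argument gives (A1) at short range.

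\subsection{Notation and background}

Throughout, $S$ is closed and orientable of genus at least three. Uniquely ergodic laminations are understood to be filling, and $|\lambda|$ is the support of $\lambda$. If $G$ contains independent pseudo-Anosov elements, then $\Lambda_G$ is the closure of the set of attracting fixed points of its pseudo-Anosov elements, and $\Delta_G$ is the set of laminations having positive intersection number with every point of $\Lambda_G$.

The curve complex $\C(S)$, with its metric $\d$, is Gromov hyperbolic \cite{MM1}. We write $\Cbar$ for the union of its vertex set and its boundary.

\begin{theorem}[Klarreich \cite{Klarreich}, Gabai \cite{Gabai}]\label{KG}
The boundary of $\C(S)$ is the space $\EL(S)$ of filling laminations, topologized by forgetting measures. Curves that converge in $\PML(S)$ to a filling $[\lambda]$ converge in $\Cbar$ to $|\lambda|$. If $|\lambda_n|\to\xi$ in $\EL(S)$, then every accumulation point of $[\lambda_n]$ is supported on $\xi$. The space $\EL(S)$ is path connected and locally path connected.
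\end{theorem}

A \emph{domain} is a proper connected essential subsurface other than a pair of pants, and we identify an annulus with its core curve. We write $\diam_Y(x)$ for the diameter of the projection of $x$ to $Y$, and $\d_Y(x,y)=\diam_Y(x\cup y)$. A curve \emph{cuts} $Y$ if its projection is nonempty.

\begin{theorem}[Masur--Minsky \cite{MM2}, Behrstock \cite{Behrstock}]\label{MMB}
There is a constant $M$ such that the following hold for all domains $Y,Z$ and all $g\in\Mod(S)$.
\begin{enumerate}
\item $\diam_Y(g\mu)\leq M$, and $\d_Y(\delta,\delta')\leq M$ for disjoint curves $\delta,\delta'$.
\item If $\partial Y$ crosses $\partial Z$ and $\d_Y(\partial Z,g\mu)>M$, then $\d_Z(\partial Y,g\mu)\leq M$.
\item A geodesic in $\C(S)$ all of whose vertices cut $Y$ has $\diam_Y\leq M$.
\end{enumerate}
\end{theorem}

More generally, for any finite set of curves $x$, the numbers $\diam_Y(gx)$ are bounded independently of $g$ and $Y$. We use this without comment. It shows that $\d_Y(g\mu,h\mu)$ is bounded linearly in the word length of $g^{-1}h$. After enlarging $M$, part (3) and hyperbolicity give the following standard fact.

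\begin{lemma}\label{nbhd}
For every $r$, each $\xi\in\EL(S)$ has a neighborhood $U$ in $\Cbar$ that contains no curve within distance $r+2$ of $\alpha$, and such that $\diam_Y(U)\leq M$ whenever $\d(\alpha,\partial Y)\leq r$. \qed
\end{lemma}

\begin{remark}
Encoding a recursively enumerable set in a finitely generated subgroup is Higman's idea \cite{Higman}, and fiber products were used to produce wild subgroups of $\Mod(S)$ by Bridson \cite{Bridson}, among others. The induction in Proposition \ref{pingpong} is modeled on the one used by Clay, Leininger and Mangahas \cite{CLM} for right--angled Artin subgroups. Our groups contain reducible elements, and we do not claim that they are finitely presented. We do not settle the conjecture for finitely presented groups, for purely pseudo-Anosov groups, or in genus two.
\end{remark}

\section{From rays to groups}\label{groupsect}

Fix an admissible ray $\omega=e_0e_1\cdots$ with vertices $v_0,v_1,\dots$, and delete from $\Theta$ everything that $\omega$ does not visit. An \emph{oriented edge} $\e$ is an edge or the reverse of an edge, and $o(\e)$ and $t(\e)$ are its initial and terminal vertices. We enlarge $B$ so that, in the situation of (A1), we also have
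\begin{equation}\label{A3}
\d_{Z_v}\big(\mu,\sigma(c)\partial Z_{v'}\big)\leq B .
\end{equation}

\subsection{The group}

Let $F$ be the free group on $x$ and $y$. The elements $w_n=x^nyx^{-n}$, for $n\geq0$, freely generate a subgroup $W$. We write $[w]\in\bigoplus_{n\geq0}\mathbb Z$ for the image of $w\in W$ in its abelianization, and $s$ for the shift $[w_n]\mapsto[w_{n+1}]$. Let $F'$ be a second copy of $F$, with $b'\in F'$ corresponding to $b\in F$.

For an edge $e$, let $N_e=\{n \mid e_n=e\}$, let $k$ be the least element of $N_e$, and set
\[
H_e=\big\langle F,F' \ \big|\ w_k^{-1}w_n=w'_{k+1}(w'_{n+1})^{-1}\ \text{ for } n\in N_e-\{k\}\big\rangle,
\qquad t_e=w_kw'_{k+1}.
\]
The left sides of the relations freely generate a subgroup of $F$, and the right sides freely generate a subgroup of $F'$. So $H_e$ is an amalgamated free product of $F$ and $F'$. In it we have $w'_{n+1}=w_n^{-1}t_e$ for all $n\in N_e$.

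\begin{lemma}\label{shift}
Suppose that $a,b\in F$ and $b'=at_e$ in $H_e$. Then $a,b\in W$, the vector $z=-[a]$ is supported on $N_e$ and has coordinate sum $1$, and $[b]=s(z)$.
\end{lemma}

\begin{proof}
The element $aw_k=b'(w'_{k+1})^{-1}$ lies in $F\cap F'$, the amalgamated subgroup. So $aw_k$ is a word in the $w_k^{-1}w_n$, and $bw_{k+1}^{-1}$ is the same word in the $w_{k+1}w_{n+1}^{-1}$. Abelianizing gives the lemma.
\end{proof}

Since $N_e$ is computable, $H_e$ is finitely generated and recursively presented. Higman's theorem \cite{Higman} says that such a group embeds in a finitely presented group, and we fix an embedding $H_e<Q_e$. Let $R_e$ and $R_{\bar e}$ be two copies of $Q_e$. Let $R$ be the free product of all the $R_\e$ amalgamated over one copy of $F$, which is identified with $F<R_e$ and with $F'<R_{\bar e}$. Then
\begin{equation}\label{meet}
R_\e\cap R_{\e'}=F\qquad\text{for }\e\neq\e'.
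\end{equation}
Define $C_\e\subset R_\e\times R_{\bar\e}$ by
\[
C_e=\{(q,qt_e)\mid q\in Q_e\},\qquad C_{\bar e}=\{(b^{-1},a^{-1})\mid (a,b)\in C_e\}.
\]
Each $C_\e$ is a coset of a subgroup of $R\times R$, and is the graph of a bijection $R_\e\to R_{\bar\e}$.

Choose finitely generated free groups $E_\e$ and put $\Phi_\e=F*E_\e$ and $\Phi=F*(*_\e E_\e)$, in such a way that there is a homomorphism $\pi\colon\Phi\to R$ that is the identity on $F$ and maps each $\Phi_\e$ onto $R_\e$.

Let $L$ be a large constant, to be specified below. For each vertex $v$, choose a homomorphism $\phi_v\colon\Phi\to\Mod(S)$ with image supported in $Z_v$ such that
\begin{equation}\label{long}
\d_{Z_v}(\mu,\phi_v(f)\mu)\geq L\qquad\text{for all } f\neq1 .
\end{equation}
To find one, start with a free group of rank two in $\Mod(Z_v)$ whose orbit map to $\C(Z_v)$ is a quasi-isometric embedding. Pass to a finite index subgroup avoiding the finitely many nontrivial elements of small displacement, and embed $\Phi$ in that subgroup.

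For an edge $e$, consider the fiber product
\[
P_e=\{(a,b)\in\Phi_e\times\Phi_{\bar e}\mid \pi(a)\text{ and }\pi(b)\text{ are the same element of }Q_e\}.
\]
As Mihailova observed \cite{Mihailova}, $P_e$ is finitely generated. Indeed, it is generated by any finite subset whose projections generate both factors, together with the pairs $(r,1)$ for $r$ in a finite normal generating set of the kernel of $\Phi_e\to Q_e$. Since $Z_{o(e)}$ and $\sigma_eZ_{t(e)}$ are disjoint, the formula
\[
j_e(a,b)=\phi_{o(e)}(a)\cdot\sigma_e\phi_{t(e)}(b)\sigma_e^{-1}
\]
defines a homomorphism $\Phi\times\Phi\to\Mod(S)$. Set $h_e=j_e(w_k^{-1},w_{k+1})\sigma_e$, where $k=\min N_e$ as above. Then
\begin{equation}\label{coset}
j_e(P_e)h_e=\big\{\phi_{o(e)}(a)\,\sigma_e\,\phi_{t(e)}(b)\ \big|\ a\in\Phi_e,\ b\in\Phi_{\bar e},\ (\pi(a),\pi(b))\in C_e\big\}.
\end{equation}

For each vertex $v$, let $x_v$ be the product of the $h_e^{\pm1}$ along some path from $v_0$ to $v$, with $x_{v_0}=1$. We define $G_0$ to be the group generated by the sets
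\[
x_{o(e)}\;j_e(P_e)h_e\;x_{t(e)}^{-1},
\]
one for each edge $e$. It is finitely generated, since the $P_e$ are. For $e=e_n$, the coset (\ref{coset}) contains $\phi_{v_n}(w_n)^{-1}\sigma_{e_n}\phi_{v_{n+1}}(w_{n+1})$. The product of these elements telescopes, and so
\begin{equation}\label{walk}
\phi_{v_0}(w_0)^{-1}\,\sigma(e_0\cdots e_{n-1})\,\phi_{v_n}(w_n)\,x_{v_n}^{-1}\in G_0\qquad\text{for all } n .
\end{equation}

\subsection{Words}

A \emph{word} over an edge path $\e_1\cdots\e_k$ is a sequence $f_0,\dots,f_k$ in $\Phi$ for which there are pairs $(a_i,b_i)\in C_{\e_i}$ with
\[
\pi(f_i)=b_ia_{i+1}\quad\text{for }0\leq i\leq k,\qquad\text{where } b_0=a_{k+1}=1 .
\]
Its \emph{value} is
\[
\phi(f_0)\,\sigma_{\e_1}\,\phi(f_1)\cdots\sigma_{\e_k}\,\phi(f_k),
\]
where each $\phi$ stands for $\phi_v$ at the appropriate vertex. Words can be concatenated and reversed, and their values are then multiplied and inverted. By (\ref{coset}), every element of $G_0$ is the value of a word over a closed path based at $v_0$. An index $i$ with $0<i<k$ is a \emph{tip} if $\e_{i+1}=\bar\e_i$.

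\begin{lemma}\label{short}
Among the words over closed paths at $v_0$ with a given value, choose one with $k$ least. Then $f_i\neq1$ for every tip $i$, and no two consecutive indices are tips.
\end{lemma}

\begin{proof}
Let $i$ be a tip and put $\e=\e_i$. Then $(a_i,b_i)$ and $(b_{i+1}^{-1},a_{i+1}^{-1})$ both lie in $C_\e$.

If $f_i=1$, these pairs have the same second coordinate, and so $a_ib_{i+1}=1$. Deleting $\e_i\e_{i+1}$ and replacing $f_{i-1},f_i,f_{i+1}$ by $f_{i-1}f_{i+1}$ gives a shorter word with the same value.

If $i+1$ is also a tip, replace $\e\bar\e\e$ by $\e$, and replace $f_{i-1},f_i,f_{i+1},f_{i+2}$ by the two entries $f_{i-1}f_{i+1}$ and $f_if_{i+2}$. The value does not change, since $\sigma_\e\phi(f_i)\sigma_\e^{-1}$ commutes with $\phi(f_{i+1})$. The result is a word, because the coset $C_\e$ contains
\[
(a_i,b_i)\,(b_{i+1}^{-1},a_{i+1}^{-1})^{-1}(a_{i+2},b_{i+2})=(a_ib_{i+1}a_{i+2},\,b_ia_{i+1}b_{i+2}).\qedhere
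\]
\end{proof}

The next lemma says that a word can travel without leaving a nontrivial entry behind only by traveling along $\omega$.

\begin{lemma}\label{legal}
Suppose that $0<i<j<k$, that none of $i,\dots,j$ is a tip, and that $f_i=\dots=f_j=1$. Then $\e_{i+1}\cdots\e_j$ is a subpath of $\omega$ or of its reverse.
\end{lemma}

\begin{proof}
For $i\leq l\leq j$, the element $b_l=a_{l+1}^{-1}$ lies in $R_{\bar\e_l}\cap R_{\e_{l+1}}$, which is $F$ by (\ref{meet}). So Lemma \ref{shift} applies to each of the edges $\e_{i+1},\dots,\e_j$, and the vectors $z_l=[b_l]=-[a_{l+1}]$ are defined and nonzero. If $\e_{l+1}=e$, then $z_l$ is supported on $N_e$ and $z_{l+1}=s(z_l)$. If $\e_{l+1}=\bar e$, then $z_{l+1}$ is supported on $N_e$ and $z_l=s(z_{l+1})$.

Choose $n$ in the support of $z_i$ and follow it under these shifts. We obtain a walk on the nonnegative integers whose steps $n\to n+1$ read $e_n$ and whose steps $n+1\to n$ read $\bar e_n$, and this walk spells $\e_{i+1}\cdots\e_j$. That path is reduced, so the walk is monotone.
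\end{proof}

\subsection{The limit set}

Let $\Z$ be the finite set of handles $\sigma(c)Z_v$, where $c$ is a path of length at most two from $v_0$ to $v$. It does not depend on $L$.

\begin{proposition}\label{pingpong}
If $L>2B+2M$, then for every nontrivial $g\in G_0$ there is a $Z\in\Z$ with $\d_Z(\mu,g\mu)\geq L-2B-M$.
\end{proposition}

\begin{proof}
Write $g$ as the value of a word as in Lemma \ref{short}. Lift its path to the universal cover of $\Theta$, a tree, and let $u_0,\dots,u_k$ be the vertices visited. Put $g_i=\sigma(\e_1\cdots\e_i)$ and $Z_i=g_iZ_{u_i}$, where $Z_{u_i}$ is the handle at the image of $u_i$. Both depend only on $u_i$, and $Z_i$ and $Z_j$ are disjoint when $u_i$ and $u_j$ are adjacent.

Going through the tips $i$ from right to left, replace the entries $f_{i-1},f_i,f_{i+1}$ by $f_{i-1}f_{i+1},f_i,1$. Call the resulting entries $f'_0,\dots,f'_k$. The product defining the value is unchanged, and Lemma \ref{short} gives
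\begin{equation}\label{collect}
f'_i\neq1\ \text{ and }\ f'_{i+1}=1\ \text{ if $i$ is a tip},\qquad f'_i=f_i\ \text{ if neither of $i\pm1$ is a tip}.
\end{equation}
Let $\tilde f_i=g_i\phi(f'_i)g_i^{-1}$, which is supported in $Z_i$. Let $p_i=\tilde f_0\cdots\tilde f_i$, with $p_{-1}=1$, and let $Y_i=p_iZ_i=p_{i-1}Z_i$. Then $g=p_kg_k$.

Call $i$ \emph{active} if $f'_i\neq1$. For active $i$, let $t$ be the least active index greater than $i$ such that $u_t$ is not adjacent to $u_i$. If there is none, call $i$ \emph{terminal} and put $t=k$.

\begin{claim}
The geodesic from $u_i$ to $u_t$ follows $\omega$. If $i$ is not terminal, its length is at least two.
\end{claim}

Tips are active, so every tip strictly between $i$ and $t$ occurs at a neighbor of $u_i$. Suppose that $t>i$ and $u_t=u_i$. Between these times, a point farthest from $u_i$ is a tip, so the path stays within distance one of $u_i$. Then $t-1$ is a tip, and $t$ is not active. This proves the second statement.

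Now suppose that the geodesic has length $\ell\geq7$. Read the path backward from $u_t$. It does not backtrack before reaching a neighbor of $u_i$. Hence $u_t,u_{t-1},\dots,u_{t-\ell+1}$ run along the geodesic, and none of $t-1,\dots,t-\ell+2$ is a tip. For $2\leq j\leq\ell-3$, the index $t-j$ is not active by the choice of $t$, and so $f_{t-j}=f'_{t-j}=1$ by (\ref{collect}). Lemma \ref{legal} now proves the claim.

\medskip
We next show by downward induction that every active $i$ satisfies
\begin{equation}\label{induct}
\d_{Y_i}(p_ig_i\mu,\,g\mu)\leq B+M .
\end{equation}
A mapping class supported in a handle disjoint from $Z_i$ fixes $Z_i$ and does not change projections to it. If $i$ is terminal, this applies to $\tilde f_{i+1},\dots,\tilde f_k$. The left side of (\ref{induct}) is then $\d_{Z_i}(g_i\mu,g_k\mu)$, which is at most $B$ by the claim and (A2).

If $i$ is not terminal, the same remark applies to $\tilde f_{i+1},\dots,\tilde f_{t-1}$. So $Y_i=p_{t-1}Z_i$ and $Y_t=p_{t-1}Z_t$, and these overlap by the claim and (A1). Applying (\ref{A3}) to the geodesic in each direction, we get
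\[
\d_{Y_i}(p_ig_i\mu,\partial Y_t)\leq B\qquad\text{and}\qquad \d_{Y_t}(\partial Y_i,\,p_{t-1}g_t\mu)\leq B .
\]
By (\ref{long}), $\d_{Y_t}(p_{t-1}g_t\mu,p_tg_t\mu)\geq L$. Together with (\ref{induct}) for $t$, this gives
\[
\d_{Y_t}(\partial Y_i,g\mu)\geq L-B-(B+M)>M .
\]
Theorem \ref{MMB}(2) gives $\d_{Y_i}(\partial Y_t,g\mu)\leq M$, and (\ref{induct}) follows.

\medskip
Finally, some index $i\leq2$ is active. If $k=0$, this holds because $g\neq1$. If $k\geq1$ and no index $i\leq2$ is active, then neither $1$ nor $2$ is a tip, and $f_0=f_1=1$. So $a_1=1$ and $b_1\in F$, using (\ref{meet}) when $k\geq2$. This contradicts Lemma \ref{shift}.

Let $i$ be the first active index. Then $p_{i-1}=1$, so $Y_i=Z_i\in\Z$, and $\d_{Z_i}(\mu,g_i\mu)\leq B$ by (A2). With (\ref{long}) and (\ref{induct}) we obtain $\d_{Z_i}(\mu,g\mu)\geq L-2B-M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
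Apply Lemma \ref{nbhd} and Theorem \ref{KG} at any filling lamination. We get a nonempty open set $O\subset\PML(S)$ and a constant $B'$ such that every curve $\delta\in O$ cuts every $Z\in\Z$ and has $\d_Z(\mu,\delta)\leq B'$. Choose $L>2B+B'+2M$.

Suppose that a pseudo-Anosov element $g\in G_0$ has its attracting fixed point in $O$. Then $g^n\alpha\in O$ for large $n$, and so $\d_Z(\mu,g^n\mu)\leq B'+M$ for all $Z\in\Z$. This contradicts Proposition \ref{pingpong}. So no such fixed point lies in $O$.

Let $G=\phi_{v_0}(w_0)\,G_0\,\phi_{v_0}(w_0)^{-1}$. Since $\phi_v(w_n)$ fixes $\partial Z_v$ and there are finitely many vertices $v$, it follows from (\ref{walk}) that the curves $\sigma(e_0\cdots e_{n-1})\alpha$ lie within a bounded distance of the orbit $G\alpha$. This orbit therefore accumulates at every point of the infinite set $\Lambda(\omega)$. In particular $G$ is not finite, reducible or virtually cyclic, and so it contains independent pseudo-Anosov elements \cite{McP}. By the previous paragraph, $\Lambda_G\neq\PML(S)$.

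When a group acting on a hyperbolic space contains independent loxodromic elements, their attracting fixed points are dense in the accumulation set of an orbit \cite[Chapter 7]{DSU}. So if $|\lambda|\in\Lambda(\omega)$, there are attracting laminations $\lambda_n$ of pseudo-Anosov elements of $G$ with $|\lambda_n|\to|\lambda|$. If $\lambda$ is uniquely ergodic, then $[\lambda_n]\to[\lambda]$ by Theorem \ref{KG}, and $[\lambda]\in\Lambda_G$.
\end{proof}

\section{Paths of handles}\label{handlesect}

Let $\H$ be the graph whose vertices are handles, with disjoint handles joined by an edge. A path in $\H$ is \emph{induced} if any two nonconsecutive vertices overlap.

\begin{lemma}\label{connected}
There is an $r_0$ with the following property. Given handles $Z,Z'$ and an edge path in $\C(S)$ from $\partial Z$ to $\partial Z'$, there is a path in $\H$ from $Z$ to $Z'$ whose boundary curves lie within $r_0$ of the given path. In particular $\H$ is connected.
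\end{lemma}

\begin{proof}
The Humphries generators of $\Mod(S)$ are the twists in a chain of curves $c_1,c_2,\dots$ and in one further curve that meets only $c_4$; see \cite{Primer}. Let $Z$ be a neighborhood of $c_1\cup c_2$. Every generator fixes $Z$ except the twist in $c_3$. That twist keeps $Z$ inside a neighborhood of $c_1\cup c_2\cup c_3$, whose complement contains a handle. Since $\Mod(S)$ is transitive on handles, $\H$ is connected.

For a curve $\delta$, let $\H(\delta)$ be the set of handles that $\delta$ does not cut. The stabilizer of $\delta$ is finitely generated and has finitely many orbits in $\H(\delta)$, and there are finitely many orbits of curves. So there is an $r_0$ such that any two handles in $\H(\delta)$ are joined by a path in $\H$ with boundary curves within $r_0$ of $\delta$. If $\delta$ and $\delta'$ are disjoint, then some component of their complement has positive genus, and so $\H(\delta)\cap\H(\delta')\neq\emptyset$. The lemma follows.
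\end{proof}

For the rest of this section, fix a finite set $\Mv\subset\Mod(S)$ with $\d(\alpha,\sigma\alpha)\leq1$ for all $\sigma\in\Mv$. A handle $Z$ is \emph{$C$--tame} if $\d(\alpha,\partial Z)\geq10$ and $\d_\beta(\mu,\partial Z)\leq C$ for every curve $\beta$ with $\d(\alpha,\beta)\leq2$. The point of the next lemma is that $C_0$ does not depend on the set $\X$ to be avoided.

\begin{lemma}\label{connect}
There are a constant $C_0$ and a set of handles, called \emph{deep}, whose boundaries form an unbounded subset of $\C(S)$, with the following property. Let $H$ and $H'$ be deep, let $\sigma\in\Mv$ with $H\neq\sigma H'$, and let $\X$ be a finite set of handles. Then there is an induced path from $H$ to $\sigma H'$ such that
\begin{enumerate}
\item each interior vertex overlaps every handle in $\X-\{H,\sigma H'\}$, and
\item $Z$ and $\sigma^{-1}Z$ are $C_0$--tame for each vertex $Z$.
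\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi_0\in\EL(S)$. For each $\sigma\in\Mv\cup\{1\}$, choose an open neighborhood $U_\sigma$ of $\sigma\xi_0$ as in Lemma \ref{nbhd} with $r=11$. By Theorem \ref{KG}, we may shrink it so that $U_\sigma\cap\EL(S)$ is connected. Let $\Omega\subset\EL(S)$ be the union of these connected sets with a path from $\xi_0$ to each $\sigma\xi_0$. Then $\Omega$ is connected and is covered by finitely many neighborhoods from Lemma \ref{nbhd}. Each neighborhood contains a curve, whose projection distances from $\mu$ are bounded. So there is a $C$ such that
\begin{equation}\label{omega}
\d_\beta(\mu,\xi)\leq C\qquad\text{whenever }\ \d(\alpha,\beta)\leq3\ \text{ and }\ \xi\in\Omega\cup\textstyle\bigcup_\sigma U_\sigma .
\end{equation}

The \emph{shadow} of a curve $\delta$ is the closure in $\Cbar$ of the set of curves joined to $\alpha$ by a geodesic that passes within distance one of $\delta$. Call $H$ deep if the shadow of $\sigma\partial H$ lies in $U_\sigma$ for every $\sigma\in\Mv\cup\{1\}$. By hyperbolicity, this holds whenever $\partial H$ is close enough to $\xi_0$.

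Now let $H$, $H'$, $\sigma$ and $\X$ be given. We first construct an infinite path leaving $H$. Concatenate the translates of a path from $H$ to $fH$ by the positive powers of a pseudo-Anosov $f$, and discard everything before the last visit to $H$. This gives a path $H,Z_1,Z_2,\dots$ in $\H$ that never returns to $H$ and whose boundary curves converge in $\Cbar$ to a point of $\EL(S)$.

Let $Y$ be the complement of $H$. The boundary of every handle other than $H$ cuts $Y$, and the projections of the $\partial Z_i$ to $Y$ form a bounded set by Lemma \ref{nbhd}. Apply to the path a high power of a pseudo-Anosov mapping class of $Y$. Such a class has positive translation length on $\C(Y)$ \cite{MM1}. So we may assume that, for all $i\geq1$, the projection of $\partial Z_i$ to $Y$ is at distance greater than $M$ from that of $\alpha$ and from those of the boundaries of the handles in $\X-\{H\}$. By Theorem \ref{MMB}(1), each $Z_i$ overlaps each of these handles. By Theorem \ref{MMB}(3), each $\partial Z_i$ is in the shadow of $\partial H$. So the boundary curves of the path lie in $U_1$ and converge to a point $\xi\in\Omega$.

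In the same way we obtain a path leaving $\sigma H'$, whose later vertices overlap the handles in $\X-\{\sigma H'\}$ and whose boundary curves lie in $U_\sigma$ and converge to a point $\xi'\in\Omega$.

We join these two paths far from $\alpha$. Choose $r\geq11$ so that the boundaries of the handles in $\X$ lie within $r$ of $\alpha$. For each $\zeta\in\Omega$, take a neighborhood from Lemma \ref{nbhd} for this $r$. Inside it choose an open neighborhood $O_\zeta$ so small that the $r_0$--neighborhood of any geodesic between curves of $O_\zeta$ lies in the larger neighborhood. Since $\Omega$ is connected, there is a finite chain of the sets $O_\zeta$ from $O_\xi$ to $O_{\xi'}$ in which consecutive sets meet, and hence share a curve. Join these curves by geodesics and apply Lemma \ref{connected}. We get a path in $\H$ between our two infinite paths. Its boundary curves lie at distance greater than $r+2$ from $\alpha$, so its vertices overlap every handle in $\X$. By (\ref{omega}), its boundary curves satisfy $\d_\beta(\mu,\,\cdot\,)\leq C+M$ whenever $\d(\alpha,\beta)\leq3$.

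We now have a path from $H$ to $\sigma H'$ satisfying (1). Take a shortest such path in the subgraph of $\H$ spanned by its vertices. It is induced and still satisfies (1). Each vertex $Z$ has $\d(\alpha,\partial Z)\geq11$ and $\d_\beta(\mu,\partial Z)\leq C+M$ for $\d(\alpha,\beta)\leq3$. As $\d(\alpha,\sigma\alpha)\leq1$, this gives (2) with $C_0$ depending only on $C$, $M$, $\mu$ and $\Mv$.
\end{proof}

\begin{proposition}\label{diagram}
For every $N$ there are a finite connected cover $\Theta_0$ of the directed rose with petals labeled by $\Mv$, and a handle diagram $\Theta$ that subdivides $\Theta_0$, with the following properties.
\begin{enumerate}
\item An edge of $\Theta_0$ over the petal $\sigma$ is divided into at least ten edges. The last has label $\sigma$ and the others have label $1$.
\item If $Z$ is a handle in the path in $\H$ determined by this edge, then $Z$ and $\sigma^{-1}Z$ are $C_0$--tame.
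\item If $c$ is a reduced path in $\Theta$ from $v$ to $v'$ that has length at least two and is contained in a reduced path of at most $N$ edges of $\Theta_0$, then $Z_v$ and $\sigma(c)Z_{v'}$ overlap.
\end{enumerate}
\end{proposition}

\begin{proof}
Free groups are residually finite, so we may choose $\Theta_0$ with girth greater than $N+1$. Reduced paths with at most $N$ edges are then embedded. Let $\mathcal P$ be the set of products of at most $N+2$ elements of $\Mv^{\pm1}$.

Choose deep handles $H_v$, one vertex of $\Theta_0$ at a time, so that
\begin{equation}\label{hubs}
\d(\partial H_v,\,p\,\partial H_{v'})\geq10\qquad\text{for } v\neq v' \text{ and } p\in\mathcal P .
\end{equation}
Next order the edges of $\Theta_0$. For an edge $e$ over $\sigma$, let $\X_e$ be the set of $\mathcal P$--translates of the handles $H_v$ and of the vertices of the paths already chosen for earlier edges. Let $\gamma_e$ be the path from $H_{o(e)}$ to $\sigma H_{t(e)}$ that Lemma \ref{connect} gives for $\X_e$. Subdivide $e$ according to $\gamma_e$, and assign handles and labels accordingly. Properties (1) and (2) hold, the length of $\gamma_e$ being at least ten by (\ref{hubs}).

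It remains to check (3). If $c$ lies in one edge of $\Theta_0$, we use that $\gamma_e$ is induced. If both ends of $c$ are vertices of $\Theta_0$, we use (\ref{hubs}). Otherwise, after reversing $c$ if necessary, its first handle is an interior vertex $Z$ of some $\gamma_e$, and one of two things happens.

In the first case the last handle is $pH_v$, where $v$ is not an endpoint of $e$ and $p$ is a product of at most $N$ elements of $\Mv^{\pm1}$. This handle lies in $\X_e$, and it is not an endpoint of $\gamma_e$ by (\ref{hubs}). So it overlaps $Z$.

In the second case the last handle is $pZ'$, with $p$ as before and $Z'$ an interior vertex of $\gamma_{e'}$ for an earlier edge $e'$. Again it lies in $\X_e$. If it were an endpoint of $\gamma_e$, then $Z'$ would be a $\mathcal P$--translate of some $H_v$. Then $Z'$ would lie in $\X_{e'}$ and would overlap itself, which is absurd. So $pZ'$ overlaps $Z$.
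\end{proof}

\section{Constructing the ray}\label{raysect}

The mapping classes $\sigma$ for which $\sigma\alpha$ is disjoint from and different from $\alpha$ generate $\Mod(S)$. Indeed, the group they generate contains the stabilizer of $\alpha$, and it is transitive on nonseparating curves because these span a connected subgraph of $\C(S)$. Fix a finite symmetric generating set $\Sigma$ of such elements, and write $|\cdot|$ for word length. In this section, $O(1)$ denotes a quantity bounded in terms of $S$, $\mu$ and $\Sigma$, and of the coordinates chosen below.

\subsection{A computable path with large accumulation set}

We use Dehn--Thurston coordinates for a pants decomposition containing $\alpha$; see \cite{PH}. For a lamination $\lambda$ that crosses $\alpha$, let $\tau(\lambda)$ be its twisting coordinate at $\alpha$ divided by $i(\alpha,\lambda)$. Then
\[
\d_\alpha(\lambda,\lambda')=|\tau(\lambda)-\tau(\lambda')|+O(1),
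\]
and the Dehn twist $T_\alpha$ adds $1$ to $\tau$; see \cite{Minsky,MM2}. For $g\in\Mod(S)$, let $\tau(g)=\tau(g\delta)$, where $\delta$ is the first curve in $\mu$ for which $g\delta$ crosses $\alpha$. The generators act on the coordinates by explicit piecewise linear formulas, so $\tau(g)$ is a rational number computable from any word for $g$. For $\beta=h\alpha$, we call $\tau(h^{-1}g')-\tau(h^{-1}g)$ the \emph{twisting of $g'$ relative to $g$ about $\beta$}. It is well defined and additive up to $O(1)$, and its absolute value is $\d_\beta(g\mu,g'\mu)+O(1)$.

In these coordinates the Thurston measure is a multiple of Lebesgue measure. By absolute continuity, it is enough to prove Theorem \ref{ray} when $\nu(E)$ is the normalized measure of the part of the cone on $E$ that lies in the unit ball of the supremum norm. There is then a constant $K$ such that
\begin{equation}\label{measure}
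\nu\{\,|\tau|\geq n\,\}\leq K/n\qquad\text{and}\qquad \nu(hE)\leq K^{|h|}\nu(E).
\end{equation}
The first inequality holds because $|\tau|\geq n$ forces $i(\alpha,\lambda)\leq1/n$ in the unit ball. The second holds because each generator preserves the Thurston measure and changes norms by a bounded factor.

We also use hierarchy paths \cite{MM2}, \cite[Theorem 4.4]{BHS}. There is a $D$ such that every $h\in\Mod(S)$ is joined to $1$ by an edge path in the Cayley graph, each vertex $x$ of which satisfies
\begin{equation}\label{hier}
\d_Y(\mu,x\mu)\leq D\,\d_Y(\mu,h\mu)+D\qquad\text{for every domain } Y,
\end{equation}
and has $x\alpha$ within $D$ of a geodesic from $\alpha$ to $h\alpha$.

\begin{lemma}\label{reference}
For every $\eta>0$ there are a constant $J$ and a computable sequence $\sigma_0,\sigma_1,\dots$ in $\Sigma$ with the following properties, where $g_k=\sigma_0\cdots\sigma_{k-1}$ and $\alpha_k=g_k\alpha$.
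\begin{enumerate}
\item $\d_{\alpha_k}(\mu,g_j\mu)\leq J^{k+1}$ for all $j,k\geq0$.
\item The $\alpha_k$ accumulate at $|\lambda|$ for all $[\lambda]$ in a set of measure greater than $1-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of filling $[\lambda]$ with $\d_{h\alpha}(\mu,\lambda)\leq J_0^{|h|+1}$ for all $h\in\Mod(S)$. If the inequality fails for $h$, then $|\tau(h^{-1}\lambda)|\geq J_0^{|h|+1}-O(|h|+1)$, which is at least $J_0^{|h|+1}/2$ when $J_0$ is large. Almost every lamination is filling, so (\ref{measure}) gives
\[
1-\nu(\mathcal D)\leq\sum_{n\geq0}|\Sigma|^n\,K^n\,\frac{2K}{J_0^{n+1}} .
\]
Fix $J_0$ so large that this is less than $\eta$.

For a constant $J_1$ to be chosen, let $\K$ be the set of $g\in\Mod(S)$ such that
\[
|\tau(h^{-1}g)-\tau(h^{-1})|\leq J_1^{n+1}\qquad\text{for every $n$ and every word $h$ of length } n .
\]
The left side is $O(|g|+1)$, uniformly in $h$. So for a given $g$ only an explicit finite set of words $h$ needs to be checked, and membership in $\K$ is decidable.

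We claim that, for $J_1$ large, the component $\K_0$ of $1$ in the subgraph of the Cayley graph spanned by $\K$ has the property that $\K_0\alpha$ accumulates at $|\lambda|$ for every $[\lambda]\in\mathcal D$. Fix $r$, and choose $h_r$ so that $h_r\alpha$ lies in a neighborhood of $|\lambda|$ given by Lemma \ref{nbhd} for the radius $r+1$. We may arrange that $h_r\alpha\to|\lambda|$ as $r\to\infty$. Follow a hierarchy path from $1$ toward $h_r$ as far as the first vertex $x_r$ with $\d(\alpha,x_r\alpha)=r$. Let $x$ be a vertex of this initial segment and let $\beta=h\alpha$.

If $\d(\alpha,\beta)>r+1$, then every vertex of a geodesic from $\alpha$ to $x\alpha$ crosses $\beta$, and so $\d_\beta(\mu,x\mu)\leq3M$. Otherwise $\d_\beta(\mu,h_r\mu)\leq\d_\beta(\mu,\lambda)+2M$, and (\ref{hier}) gives
\[
\d_\beta(\mu,x\mu)\leq D\big(J_0^{|h|+1}+2M\big)+D .
\]
So $x\in\K$, provided that $J_1$ is large in terms of $J_0$, $D$ and $M$. Thus $x_r\in\K_0$. Since $x_r\alpha$ lies within $D$ of a geodesic from $\alpha$ to $h_r\alpha$, we have $x_r\alpha\to|\lambda|$. This proves the claim.

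List the words $u$ in $\Sigma$ all of whose prefixes lie in $\K$, ordered by length and then lexicographically, and let $\sigma_0\sigma_1\cdots$ be the concatenation of the words $uu^{-1}$. This sequence is computable, and the $g_k$ run through all of $\K_0$, which gives (2). Since $g_j\in\K$ and $g_k$ is a word of length $k$, we have (1) with $J=J_1+O(1)$.
\end{proof}

\subsection{Adding twists}

Fix the sequence from Lemma \ref{reference}, and let $T_k$ be the Dehn twist in $\alpha_k$. The curves $\alpha_k$ and $\alpha_{k+1}$ are distinct and disjoint, so $T_k$ and $T_{k+1}$ commute. Let $A$ be a large integer, and set
\[
r_k=\begin{cases} \phantom{-}A^{k+1}& k\equiv0,1\pmod 4,\\ -A^{k+1}& k\equiv2,3\pmod 4.\end{cases}
\]
Note that $r_{k-1}$ and $r_{k+1}$ have opposite signs. \emph{Stage $k$} is the finite sequence of elements
\[
T_k^{\,a}\,T_{k+1}^{\,b}\,g_k=g_k\,T_\alpha^{\,a}\,T_{\sigma_k\alpha}^{\,b},
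\]
where $(a,b)$ moves by unit steps in a straight line from $(r_k,0)$ to $(r_k,r_{k+1})$, and then in a straight line to $(0,r_{k+1})$. The first element of stage $k+1$ is the last element of stage $k$ multiplied on the right by $\sigma_k$. List the stages in order to obtain a sequence $p_0,p_1,p_2,\dots$. The steps $p_m^{-1}p_{m+1}$ form a computable sequence in the finite set
\[
\Mv=\Sigma\cup\big\{\,T_\beta^{\pm1}\ \big|\ \beta\in\{\alpha\}\cup\Sigma\alpha\,\big\},
\]
which does not depend on $A$. Every element of $\Mv$ moves $\alpha$ a distance at most one. Let $C_0$ be the constant of Lemma \ref{connect} for this $\Mv$.

If $p$ is in stage $k$, then $p\alpha=\alpha_k$ and $p\sigma_k\alpha=\alpha_{k+1}$. Moreover, for $l=k$ or $l=k+1$, the exponent of $T_l$ in $p$ is $r_l$. We fix such an $l$ and call $\alpha_l$ the \emph{loaded curve} of $p$.

For $p=T_k^aT_{k+1}^bg_k$ and any nonseparating curve $\beta$, the twisting of $p$ relative to $g_k$ about $\beta$ is, up to $O(1)$,
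\begin{equation}\label{twist}
a\ \text{ if }\beta=\alpha_k,\qquad b\ \text{ if }\beta=\alpha_{k+1},\qquad 0\ \text{ otherwise.}
\end{equation}
Indeed, if $\beta$ crosses one of the two curves, then both $p\mu$ and $g_k\mu$ project to $\beta$ close to that curve. If it crosses neither, then (\ref{twist}) can be read off from Dehn--Thurston coordinates for a pants decomposition containing all three curves.

\begin{lemma}\label{ballast}
There is an $N$, independent of $A$, with the following property. For every finite set $\Y$ of $C_0$--tame handles and all sufficiently large $A$, there is a $B_0$ such that, for all $Z,Z'\in\Y$ and all $m,m'\geq0$,
\begin{enumerate}
\item $\d_{p_mZ}(p_m\mu,p_{m'}\mu)\leq B_0$, and
\item $p_mZ$ and $p_{m'}Z'$ overlap if $|m-m'|>N$.
\end{enumerate}
The constant $N$ does not depend on $\Y$.
\end{lemma}

\begin{proof}
Write $p=p_m$ and $q=p_{m'}$, and suppose that these lie in stages $k$ and $j$. Let $\beta=\alpha_l$ be the loaded curve of $p$. Since $\d(p\alpha,\beta)\leq1$ and $Z$ is tame, we have
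\begin{equation}\label{tame}
\d(\beta,p\,\partial Z)\geq9\qquad\text{and}\qquad\d_\beta(p\mu,p\,\partial Z)\leq C_0 .
\end{equation}
Let $c$ be the exponent in $q$ of the twist in $\beta$, with $c=0$ if $\beta\notin\{\alpha_j,\alpha_{j+1}\}$. By Lemma \ref{reference}(1), $\d_\beta(g_k\mu,g_j\mu)\leq2J^{l+1}$. So (\ref{twist}) shows that, for large $A$,
\begin{equation}\label{gap}
|c|\leq A^l\quad\Longrightarrow\quad\d_\beta(p\mu,q\mu)\geq A^{l+1}-A^l-2J^{l+1}-O(1)\geq A/2 .
\end{equation}

We prove (1). The curve $\beta$ crosses $p\,\partial Z$, and $p^{-1}\beta\in\{\alpha\}\cup\Sigma\alpha$. So $\d_{pZ}(p\mu,\beta)=O(1)$. If $\beta\in\{\alpha_j,\alpha_{j+1}\}$, then $\d_{pZ}(q\mu,\beta)=O(1)$ for the same reason. If not, then $c=0$, and (\ref{tame}) and (\ref{gap}) give $\d_\beta(p\,\partial Z,q\mu)\geq A/2-C_0>M$. By Theorem \ref{MMB}(2), $\d_{pZ}(\beta,q\mu)\leq M$. This proves (1).

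For (2), suppose that $m'\leq m$ and that $pZ$ and $qZ'$ do not overlap. Their boundaries are then disjoint or equal, so $q\,\partial Z'$ crosses $\beta$ by (\ref{tame}). It follows that
\[
\d_\beta(p\mu,q\mu)\leq C_0+M+\d_\beta(q\,\partial Z',q\mu).
\]
The last term is bounded in terms of $\Y$, so the right side is less than $A/2$ when $A$ is large. If $j\leq k-2$, then $|c|\leq A^{j+2}\leq A^l$, and this contradicts (\ref{gap}). So $j=k$ or $j=k-1$.

Each of $\alpha_j,\alpha_k,\alpha_{k+1}$ is now within distance two of both $p\alpha$ and $q\alpha$. Tameness of $Z$ and $Z'$ gives $\d_{\beta'}(p\mu,q\mu)\leq2C_0+M$ for each such curve $\beta'$. Let $(a,b)$ and $(a',b')$ be the exponents of $p$ and $q$. Below, $C_1$ denotes a constant of the form $2C_0+M+O(1)$.

\medskip\noindent\textbf{Case 1.} $j=k$.

By (\ref{twist}), $|a-a'|$ and $|b-b'|$ are at most $C_1$. So $m-m'=|a-a'|+|b-b'|\leq2C_1$.

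\medskip\noindent\textbf{Case 2.} $j=k-1$.

We use (\ref{twist}) and the fact that $g_{k-1}$ and $g_k$ differ by a generator. If $\alpha_{k-1}\neq\alpha_{k+1}$, then twisting about these two curves gives $|a'|\leq C_1$ and $|b|\leq C_1$. If $\alpha_{k-1}=\alpha_{k+1}$, then twisting about this curve gives $|a'-b|\leq C_1$. Since $r_{k-1}$ and $r_{k+1}$ have opposite signs, we again have $|a'|,|b|\leq C_1$. When $A>C_1$, this puts $q$ on the second segment of stage $k-1$ and $p$ on the first segment of stage $k$. So $m-m'=|a'|+|b|+1\leq2C_1+1$.

\medskip
Thus (2) holds for any integer $N\geq2C_1+1$.
\end{proof}

\subsection{Admissibility}

\begin{proof}[Proof of Theorem \ref{ray}]
We make our choices in the following order. The set $\Mv$ determines $C_0$, and hence the constant $N$ of Lemma \ref{ballast}. Let $\Theta_0$ and $\Theta$ be given by Proposition \ref{diagram} for $N+2$. Let $\Y$ be the finite set of all the handles $Z$ and $\sigma^{-1}Z$ that appear in part (2) of that proposition. Finally, choose $A$ large enough for $\Y$ in Lemma \ref{ballast}.

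The steps $p_m^{-1}p_{m+1}$ describe a directed path in the rose. Lift it to $\Theta_0$, and let $\omega$ be the resulting ray in $\Theta$. It is computable. The product of the labels along its first $m$ edges of $\Theta_0$ is $p_0^{-1}p_m$, and $p_m\alpha=\alpha_k$ when $p_m$ is in stage $k$. So $p_0\Lambda(\omega)$ contains every accumulation point of the $\alpha_k$. Lemma \ref{reference}(2) gives the statement about measure, with $h=p_0$.

It remains to verify (A1) and (A2) for a path $c$ that follows $\omega$. If $c$ has length at most six, then it is contained in a reduced path of at most two edges of $\Theta_0$. So (A1) follows from Proposition \ref{diagram}(3), and (A2) holds because there are finitely many such paths.

Otherwise, lift $\omega$ to a ray $\tilde\omega$ in the universal cover, and lift $c$ so that all but its first three and last three edges lie in $\tilde\omega$. To a vertex $u$ of the universal cover associate the element $g(u)=p_0\,\sigma(c_u)$, where $c_u$ is the geodesic from the origin of $\tilde\omega$ to $u$, and the handle $g(u)Z_u$. Let $u$ and $u'$ be the endpoints of the lift of $c$. Properties (A1) and (A2) for $c$ say that $g(u)Z_u$ and $g(u')Z_{u'}$ overlap, and that $\d_{g(u)Z_u}(g(u)\mu,g(u')\mu)$ is uniformly bounded.

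Number the vertices of $\tilde\omega$ that lie over vertices of $\Theta_0$ by $0,1,2,\dots$. Each edge of $\Theta_0$ is divided into at least ten edges. So $u$ lies on a lifted edge of $\Theta_0$ that is incident to one of these vertices, say the $m$th. By Proposition \ref{diagram}(1) and (2),
\[
g(u)Z_u=p_mZ\ \text{ for some }Z\in\Y,\qquad\text{and}\qquad p_m^{-1}g(u)\in\Mv^{\pm1}\cup\{1\}.
\]
The same holds for $u'$, with some index $m'$ and some $Z'\in\Y$.

Now (A2) follows from Lemma \ref{ballast}(1), with $B=B_0+O(1)$. If $|m-m'|>N$, then (A1) follows from Lemma \ref{ballast}(2). If $|m-m'|\leq N$, then $c$ is contained in a reduced path of at most $N+2$ edges of $\Theta_0$, and (A1) follows from Proposition \ref{diagram}(3). So $\omega$ is admissible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, Tameness of hyperbolic 3-manifolds, arXiv:math/0405568.

\bibitem{Behrstock} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).

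\bibitem{BHS} J. Behrstock, M. Hagen and A. Sisto, Hierarchically hyperbolic spaces II: combination theorems and the distance formula, \emph{Pacific J. Math.} 299 (2019).

\bibitem{Bridson} M. Bridson, On the subgroups of right-angled Artin groups and mapping class groups, \emph{Math. Res. Lett.} 20 (2013).

\bibitem{CG} D. Calegari and D. Gabai, Shrinkwrapping and the taming of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 19 (2006).

\bibitem{Canary} R. Canary, Ends of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 6 (1993).

\bibitem{CLM} M. Clay, C. Leininger and J. Mangahas, The geometry of right-angled Artin subgroups of mapping class groups, \emph{Groups Geom. Dyn.} 6 (2012).

\bibitem{DSU} T. Das, D. Simmons and M. Urba\'nski, \emph{Geometry and dynamics in Gromov hyperbolic metric spaces}, Amer. Math. Soc., 2017.

\bibitem{Primer} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

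\bibitem{FMo} B. Farb and L. Mosher, Convex cocompact subgroups of mapping class groups, \emph{Geom. Topol.} 6 (2002).

\bibitem{Gabai} D. Gabai, Almost filling laminations and the connectivity of ending lamination space, \emph{Geom. Topol.} 13 (2009).

\bibitem{Gadre} V. Gadre, The limit set of the handlebody set has measure zero, arXiv:1105.2980.

\bibitem{Higman} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961).

\bibitem{KLshadows} A. Kent and C. Leininger, Shadows of mapping class groups: capturing convex cocompactness, \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{KLsurvey} A. Kent and C. Leininger, Subgroups of mapping class groups from the geometrical viewpoint, \emph{Contemp. Math.} 432 (2007); arXiv:math/0702034.

\bibitem{KLuniform} A. Kent and C. Leininger, Uniform convergence in the mapping class group, \emph{Ergodic Theory Dynam. Systems} 28 (2008); arXiv:0704.2587.

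\bibitem{Kerckhoff} S. Kerckhoff, The measure of the limit set of the handlebody group, \emph{Topology} 29 (1990).

\bibitem{Klarreich} E. Klarreich, The boundary at infinity of the curve complex and the relative Teichm\"uller space, \emph{Groups Geom. Dyn.} 16 (2022).

\bibitem{Masur82} H. Masur, Interval exchange transformations and measured foliations, \emph{Ann. of Math.} 115 (1982).

\bibitem{Masur86} H. Masur, Measured foliations and handlebodies, \emph{Ergodic Theory Dynam. Systems} 6 (1986).

\bibitem{MM1} H. Masur and Y. Minsky, Geometry of the complex of curves I: hyperbolicity, \emph{Invent. Math.} 138 (1999).

\bibitem{MM2} H. Masur and Y. Minsky, Geometry of the complex of curves II: hierarchical structure, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{McP} J. McCarthy and A. Papadopoulos, Dynamics on Thurston's sphere of projective measured foliations, \emph{Comment. Math. Helv.} 64 (1989).

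\bibitem{Mihailova} K. Mihailova, The occurrence problem for direct products of groups, \emph{Dokl. Akad. Nauk SSSR} 119 (1958).

\bibitem{Minsky} Y. Minsky, Extremal length estimates and product regions in Teichm\"uller space, \emph{Duke Math. J.} 83 (1996).

\bibitem{PH} R. Penner with J. Harer, \emph{Combinatorics of train tracks}, Princeton Univ. Press, 1992.

\bibitem{Veech} W. Veech, Gauss measures for transformations on the space of interval exchange maps, \emph{Ann. of Math.} 115 (1982).

\end{thebibliography}

\end{document}
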